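\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nrd}{Nrd}

\newtheorem{definition}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{exam}{Example}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\p}{\mathfrak{p}}

\begin{document}

\title{Hyperbolic Manifolds with Long Systoles from Rank-Metric Codes}
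\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The systole of a closed hyperbolic $n$-manifold is at most logarithmic in its
volume, and the best constant in front of the logarithm is unknown. Principal
congruence covers of arithmetic manifolds give the constant $8/(n(n+1))$. This
value is sharp for such covers, which leaves open whether other congruence
covers can do better.

In this paper it is shown that they can, in every dimension $n\geq5$. The new
constants are $2/7$ for $n=5$ and $48/((n+1)(3n+14))$ for $n\geq6$. They
exceed half of the volume upper bound in dimensions five, six and seven, and
for large $n$ they are nearly twice the principal congruence constant. The
covers are defined by placing alternating rank-metric codes in the layers of
the congruence filtration. The construction is explicit and applies to all
arithmetic lattices of the first and second type, cocompact or not.
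\end{abstract}

\section{Introduction}

The \emph{systole} $\sys(M)$ of a hyperbolic manifold $M$ of finite volume is
the length of its shortest closed geodesic. A basic extremal problem asks how
long the systole can be when the volume is given. Let $S_n(V)$ be the supremum
of the systoles of closed hyperbolic $n$-manifolds of volume at most $V$, and
put
$$
\beta_n=\liminf_{V\to\infty}\frac{S_n(V)}{\log V}.
$$
An open ball of radius $\sys(M)/2$ embeds in a closed manifold $M$, so that
$\beta_n\leq 2/(n-1)$. We call this the \emph{volume bound}.

The standard source of lower bounds is arithmetic. One starts from an
arithmetic lattice and keeps the elements that are congruent to the identity
modulo a large ideal. Murillo \cite{Mur} proved in this way that
\begin{equation}\label{eq:murillo}
\beta_n\geq\frac{8}{n(n+1)},
\end{equation}
and in an appendix to the same paper D\'oria and Murillo proved that the
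constant is sharp for these \emph{principal} congruence covers. Any progress
must therefore come from other subgroups.

Our starting point is that a principal congruence condition treats all elements
alike, although they are not equally likely to be short. If $g\equiv1$ modulo
an ideal of norm $N$ and $g-1$ has rank $r$, then the translation length of $g$
is at least $\max(r,4)\log N-O(1)$. Hence only the elements of rank two and
four prevent us from improving \eqref{eq:murillo}. Matrices of low rank can be
excluded by a rank-metric code, at the price of $O(n)$ linear conditions, while
one more step in the principal filtration costs $n(n+1)/2$ conditions. This
leads to the constants
\begin{equation}\label{eq:Cn}
C_5=\frac27,\qquad C_n=\frac{48}{(n+1)(3n+14)}\quad(n\geq6).
\end{equation}
We will prove that $\beta_n\geq C_n$, and that this growth occurs along
congruence covers. The exact value of $\beta_n$ is not determined here.

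\subsection{Related work}

Buser and Sarnak \cite{BS} obtained the constant $4/3$ for congruence covers of
arithmetic surfaces. Katz, Schaps and Vishne \cite{KSV} extended this result
and obtained $2/3$ in dimension three. Logarithmic growth in all dimensions
goes back to Gromov \cite{Gro}, and \eqref{eq:murillo} made the constant
explicit for lattices of the first type. Principal congruence covers of other
locally symmetric spaces are treated in \cite{LLM,Kim,EKM}, and a recent survey
is \cite{Sur}. We know of no published improvement of \eqref{eq:murillo} for
$n\geq5$.

A natural point of comparison is $1/(n-1)$, half of the volume bound. It is the
analogue of the Erd\H{o}s--Sachs bound for the girth of regular graphs
\cite{ES}, and of the Gilbert--Varshamov bound for codes. The constant in
\eqref{eq:murillo} is below $1/(n-1)$ as soon as $n\geq6$.

Our proof combines known tools. Bounding a length through the norm of a non-zero
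algebraic integer is the method of \cite{BS,KSV,Mur}, where that integer comes
from a trace. We apply it to a determinant, as is done for the non-vanishing
determinant property of space-time codes \cite{BR}. The use of the spin group,
which we need for elements of rank two, is due to Murillo \cite{Mur}. Codes of
alternating matrices were introduced by Delsarte and Goethals \cite{DG}, and
the rank estimate in Section \ref{sec:codes} is the one of Delsarte and
Gabidulin \cite{Del,Gab}. Stacking nested codes along the powers of a prime is
familiar from Construction D for Euclidean lattices \cite{BaSl}.

\subsection{Organization and contributions}

Section \ref{sec:arith} recalls arithmetic lattices and their congruence
filtration. In Section \ref{sec:rank} the translation length of $g$ is bounded
in terms of the rank of $g-1$. The codes are constructed in Section
\ref{sec:codes}, and in Section \ref{sec:covers} they are turned into subgroups
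and the main theorem is proved. Section \ref{sec:low} discusses low dimensions,
and Section \ref{sec:conc} concludes.

The contributions are the following.
\begin{itemize}
\item For $n\geq5$, every arithmetic hyperbolic $n$-orbifold of the first or
second type has arbitrarily large covers with $\sys\geq C_n\log\vol-O(1)$
(Theorem \ref{thm:main}).
\item The constant $8/(n(n+1))$ is therefore not optimal among congruence
covers in any dimension $n\geq5$. The ratio of $C_n$ to this constant tends to
$2$.
\item We obtain $\beta_5\geq2/7$ and $\beta_6\geq3/14$. Each of these bounds is
larger than both $8/(n(n+1))$ and $1/(n-1)$.
\end{itemize}

\subsection{Notations}

The following notation is used in all sections.
\begin{itemize}
\item $n\geq5$ is the dimension, $m=n+1$, and $D=m(m-1)/2$.
\item $\HH^n$ has curvature $-1$, and $\SO^\circ(n,1)$ is its group of
orientation preserving isometries.
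\item $\ell(g)$ is the translation length of an isometry $g$.
\item $\Alt_m(R)$ is the module of alternating $(m\times m)$ matrices over a
ring $R$. It is free of rank $D$.
\item $F$ is a totally real number field of degree $d$, with ring of integers
$\OO_F$ and real embeddings $\sigma_1,\dots,\sigma_d$. We identify $F$ with
$\sigma_1(F)$.
\end{itemize}

\section{Arithmetic hyperbolic manifolds}\label{sec:arith}

We first describe the lattices we work with. The language of algebras with
involution \cite{KMRT} lets us treat the first and the second type together.

\subsection{Definitions}

\begin{definition}
Let $\A$ be a central simple $F$-algebra of degree $m$ with an orthogonal
involution $\tau$. The pair $(\A,\tau)$ is \emph{admissible} if for every $i$
we have $\A\otimes_{\sigma_i}\R\cong M_m(\R)$, with $\tau$ adjoint to a form
that has signature $(n,1)$ for $i=1$ and is definite for $i>1$.
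\end{definition}

Let $G=\Spin(\A,\tau)$ and let $\rho:G\to\SO(\A,\tau)$ be the double cover.
Choose an $\OO_F$-order $\OO\subset\A$ with $\tau(\OO)=\OO$, for example the
intersection of any order with its image under $\tau$, and set
$$
\Gamma=\OO\cap\rho(G(F)).
$$
This is the image of a congruence subgroup of $G(F)$. By the theorem of Borel
and Harish-Chandra \cite{BHC}, the embedding $\sigma_1$ makes $\Gamma$ a
lattice in $\SO^\circ(n,1)$.

\begin{definition}
A hyperbolic orbifold $\Gamma_M\backslash\HH^n$ is \emph{arithmetic of
classical type} if, after a conjugation, $\Gamma_M$ is commensurable with such
a group $\Gamma$. It is a \emph{congruence} orbifold if $\Gamma_M$ also
contains the image of a congruence subgroup of $G(F)$.
\end{definition}

The \emph{first type} is the case $\A=M_m(F)$, and the \emph{second type} is
the case of a matrix algebra over a quaternion division algebra. These are all
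the arithmetic lattices in dimension $n\geq5$, apart from the trialitarian
lattices in dimension seven \cite{BBKS}, which we do not consider.

\begin{exam}\label{ex:sqrt2}
Let $F=\Q(\sqrt2)$ and $\A=M_m(F)$, with $\tau$ adjoint to
$$
-\sqrt2\,x_0^2+x_1^2+\cdots+x_n^2 .
$$
The conjugate form is definite, so the pair is admissible and the form is
anisotropic over $F$. Thus $\Gamma$ is cocompact.
\end{exam}

The next lemma is the only property of the spin group that we need. It is a
form of the classical formula for the spinor norm.

\begin{lemma}\label{lem:square}
For every $g\in\Gamma$, the reduced norm $\Nrd((1+g)/2)$ is a square in $F$.
\end{lemma}

\begin{IEEEproof}
Write $g=\rho(s)$ with $s\in G(F)$, and let $k=\lfloor m/2\rfloor$. The
eigenvalues of $g$ are $x_1^{\pm1},\dots,x_k^{\pm1}$, together with $1$ if $m$
is odd. Let $\chi$ be the character of the spin representation of dimension
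$2^k$, which for even $m$ is the sum of the two half-spin representations. The
value $\chi(s)$ is the reduced trace of $s$ from the Clifford algebra of
$(\A,\tau)$ down to $F$, so $\chi(s)\in F$. The weights of this representation
are $(\pm\frac12,\dots,\pm\frac12)$, whence
$$
\chi(s)^2=\prod_{j=1}^k(1+x_j)(1+x_j^{-1})=4^k\Nrd\Big(\frac{1+g}2\Big),
$$
and the claim follows.
\end{IEEEproof}

\subsection{The congruence filtration}

Fix a prime $\p$ of $\OO_F$ that does not divide $2$, at which $\A$ splits and
$\OO$ is maximal. This excludes finitely many primes. Let $R$ be the completion
of $\OO_F$ at $\p$, with uniformizer $\pi$ and residue field $\F_q$. We
identify $\OO\otimes R$ with $M_m(R)$. Then $\tau(X)=J^{-1}X^TJ$ for a
symmetric matrix $J$. Since $\tau$ preserves $M_m(R)$, the matrix $J$
normalizes $M_m(R)$, and after scaling we may assume that $J\in\GL_m(R)$. Every
$g\in\Gamma$ satisfies
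\begin{equation}\label{eq:orth}
g^TJg=J.
\end{equation}

\begin{definition}
For $a\geq1$ let $\Gamma(\p^a)=\{g\in\Gamma\mid g\equiv1\bmod\pi^a\}$. The
\emph{depth} $u(g)$ of an element $g\neq1$ of $\Gamma$ is the largest $u\geq0$
such that $g\equiv1\bmod\pi^u$.
\end{definition}

Between the depths $a$ and $2a$ the group law is additive. This is what will
allow us to define subgroups by linear codes.

\begin{lemma}\label{lem:phi}
For $a\geq1$, the rule $g\mapsto J(g-1)\bmod\pi^{2a}$ defines a homomorphism
$$
\phi_a:\Gamma(\p^a)\longrightarrow\pi^a\Alt_m(R)/\pi^{2a}\Alt_m(R).
$$
Moreover, $[\Gamma:\Gamma(\p^a)]\leq q^{m^2+aD}$.
\end{lemma}

\begin{IEEEproof}
Let $g=1+X\in\Gamma(\p^a)$ and $Y=JX$. By \eqref{eq:orth} we have
$Y+Y^T=-X^TJX\equiv0\bmod\pi^{2a}$. As $2$ is a unit in $R$, the matrix $Y$ is
congruent modulo $\pi^{2a}$ to $(Y-Y^T)/2\in\pi^a\Alt_m(R)$. The map is a
homomorphism because $gh-1\equiv(g-1)+(h-1)\bmod\pi^{2a}$ for
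$g,h\in\Gamma(\p^a)$.

Reducing $\phi_a$ modulo $\pi^{a+1}$ gives a homomorphism with kernel
$\Gamma(\p^{a+1})$ into a group of order $q^D$. Hence
$[\Gamma(\p^a):\Gamma(\p^{a+1})]\leq q^D$ for all $a\geq1$. Together with
$[\Gamma:\Gamma(\p)]\leq q^{m^2}$, this proves the bound on the index.
\end{IEEEproof}

\section{Rank and translation length}\label{sec:rank}

We now show that, at a given depth, elements of higher rank obey a stronger
lower bound on their length.

\begin{definition}
The \emph{rank} $r(g)$ of $g\in\Gamma$ is the rank of the matrix $g-1$ in
$\A\otimes K\cong M_m(K)$, where $K$ is a field that splits $\A$.
\end{definition}

The rank does not depend on $K$, since $\dim_F (g-1)\A=m\,r(g)$. In particular,
it may be computed either over $\R$ or over the completion at $\p$.

A loxodromic element $g$ of $\SO^\circ(n,1)$ is conjugate to the direct sum of
a $(2\times2)$ block with eigenvalues $e^{\pm\ell(g)}$ and a rotation in
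$\SO(n-1)$. It is therefore semisimple, and its rank is even and at least two.
An elliptic element is semisimple with all eigenvalues on the unit circle, and
has $\ell(g)=0$.

\begin{proposition}\label{prop:length}
Let $g\neq1$ be an elliptic or loxodromic element of $\Gamma$ with rank $r$ and
depth $u$. Then
\begin{equation}\label{eq:rank}
\ell(g)\geq ru\log q-md\log2 .
\end{equation}
If $g$ is loxodromic, then also
\begin{equation}\label{eq:four}
\ell(g)\geq 4u\log q-md\log2 .
\end{equation}
\end{proposition}

\begin{IEEEproof}
Put $\ell=\ell(g)$, and let $\delta$ be the $r$th elementary symmetric function
of the eigenvalues of $g-1$. Up to sign it is a coefficient of the reduced
characteristic polynomial of $g-1\in\OO$, so $\delta\in\OO_F$. Since $g-1$ is
semisimple of rank $r$, it has exactly $r$ non-zero eigenvalues and $\delta$ is
their product. Thus $\delta\neq0$. Over $R$, the number $\delta$ is the sum of
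the principal $(r\times r)$ minors of $g-1$, and so $\delta\in\p^{ru}$.

At $\sigma_i$ with $i>1$ all eigenvalues of $g$ lie on the unit circle, which
gives $|\sigma_i(\delta)|\leq2^m$. At $\sigma_1$ the only possible eigenvalues
off the unit circle are $e^{\pm\ell}$, and
$(e^\ell-1)(1-e^{-\ell})\leq e^\ell$. Hence $|\sigma_1(\delta)|\leq2^me^\ell$.
We conclude that
$$
q^{ru}\leq|N_{F/\Q}(\delta)|\leq2^{md}e^{\ell},
$$
which is \eqref{eq:rank}.

Now let $g$ be loxodromic. If $r\geq4$, then \eqref{eq:four} follows from
\eqref{eq:rank}, so suppose that $r=2$. The reduced characteristic polynomial
of $g$ is then $(x-1)^{m-2}(x^2-yx+1)$, where $y=2\cosh\ell\in\OO_F$ and
$|\sigma_i(y)|\leq2$ for $i>1$. Here $\Nrd((1+g)/2)=(y+2)/4$. By Lemma
\ref{lem:square} we have $y+2=w^2$ for some $w\in F$, and $w$ is integral
because $y$ is. Consequently
$$
(2-w)(2+w)=2-y=\delta\in\p^{2u}\setminus\{0\}.
$$
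The two factors on the left add up to $4$, so $\p$ divides at most one of them.
Changing the sign of $w$ if necessary, we get $0\neq2-w\in\p^{2u}$. Furthermore
$|\sigma_i(2-w)|\leq4$ for $i>1$, and
$|2-w|\leq2+2\cosh(\ell/2)\leq4e^{\ell/2}$. Taking the norm gives
$q^{2u}\leq4^de^{\ell/2}$, that is, $\ell\geq4u\log q-4d\log2$. As $m\geq4$,
this implies \eqref{eq:four}.
\end{IEEEproof}

\begin{remark}
Inequality \eqref{eq:four} is essentially Murillo's estimate \cite{Mur}.
Together with Lemma \ref{lem:phi} it gives the constant $4/D=8/(n(n+1))$ for
the groups $\Gamma(\p^a)$. Our gain will come from \eqref{eq:rank} with
$r\geq6$.
\end{remark}

\section{Alternating rank-metric codes}\label{sec:codes}

In order to use Proposition \ref{prop:length}, we need large spaces of
alternating matrices in which no non-zero element has small rank. We include the
proof, since we want nested spaces and both parities of $m$.

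Let $\omega_1,\dots,\omega_m$ be a basis of $\F_{q^m}$ over $\F_q$. For
$Y=(y_{\mu\nu})\in\Alt_m(\F_q)$ and $i\in\Z/m\Z$, define the \emph{syndrome}
$$
s_i(Y)=\sum_{\mu,\nu=1}^m y_{\mu\nu}\,\omega_\mu\,\omega_\nu^{q^i}\in\F_{q^m}.
$$

\begin{definition}
For $j\geq1$ let
$\Sc_j=\{Y\in\Alt_m(\F_q)\mid s_1(Y)=\cdots=s_j(Y)=0\}$.
\end{definition}

\begin{proposition}[cf. \cite{DG,Del,Gab}]\label{prop:code}
The sets $\Sc_1\supseteq\Sc_2\supseteq\cdots$ are $\F_q$-subspaces of
$\Alt_m(\F_q)$. The codimension of $\Sc_j$ is at most $jm$, and every non-zero
matrix in $\Sc_j$ has rank at least $2j+2$.
\end{proposition}

\begin{IEEEproof}
Each syndrome is an $\F_q$-linear map into a space of dimension $m$, which
gives the bound on the codimension.

Let $0\neq Y\in\Sc_j$ and write $s_i=s_i(Y)$. The Moore matrix
$B=(\omega_\mu^{q^i})_{i,\mu}$, with rows indexed by $\Z/m\Z$, is invertible.
Hence $W=BYB^T$ is an alternating matrix of the same rank as $Y$. Its entries
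are
$$
W_{i,i'}=(s_{i'-i})^{q^i}.
$$
From $W_{0,0}=0$ and $W_{i,0}=-W_{0,i}$ we see that $s_i=0$ for
$-j\leq i\leq j$. Since $W\neq0$, there is a least positive integer $e$ with
$s_e\neq0$, and $e\geq j+1$. It follows that
$$
s_{e-1}=s_{e-2}=\cdots=s_{e-(2j+1)}=0 .
$$
The square matrix $(W_{i,e+i'})_{0\leq i,i'\leq2j+1}$ is thus upper triangular,
with the non-zero diagonal entries $s_e^{q^i}$. It is invertible, so $W$ has
rank at least $2j+2$.
\end{IEEEproof}

Only $\Sc_2$ and $\Sc_3$ will be used. Note that $\Sc_3=\{0\}$ when $m\leq7$.

\section{Congruence covers from codes}\label{sec:covers}

We are now ready to put the codes into the congruence filtration.

\subsection{The subgroups}

Let $k_j=\dim\Sc_j$. Choose an $R$-basis $Z_1,\dots,Z_D$ of $\Alt_m(R)$ such
that, for $j=2,3$, the reductions of $Z_1,\dots,Z_{k_j}$ modulo $\pi$ form a
basis of $\Sc_j$. Any lift of a basis of $\Alt_m(\F_q)$ adapted to
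$\Sc_3\subseteq\Sc_2$ has this property. Given integers
$$
1\leq a\leq b\leq c\leq2a,
$$
we put
$$
\Lambda=\bigoplus_{i\leq k_3}\pi^aRZ_i\ \oplus
\bigoplus_{k_3<i\leq k_2}\pi^bRZ_i\ \oplus\bigoplus_{i>k_2}\pi^cRZ_i .
$$
Then $\pi^{2a}\Alt_m(R)\subseteq\pi^c\Alt_m(R)\subseteq\Lambda
\subseteq\pi^a\Alt_m(R)$.

\begin{definition}
The \emph{code subgroup} with parameters $(a,b,c)$ is
$$
\Gamma(a,b,c)=\phi_a^{-1}\big(\Lambda/\pi^{2a}\Alt_m(R)\big).
$$
\end{definition}

By Lemma \ref{lem:phi} this is a subgroup of $\Gamma(\p^a)$. It contains
$\Gamma(\p^c)$, so it is a congruence subgroup. The codes need not be invariant
under conjugation, and we do not require $\Gamma(a,b,c)$ to be normal in
$\Gamma$.

\begin{proposition}\label{prop:subgroup}
The code subgroup has the following properties.
\begin{enumerate}
\item Its index satisfies
$$
\log_q[\Gamma:\Gamma(a,b,c)]\leq m^2+aD+3m(b-a)+2m(c-b).
$$
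\item Each of its loxodromic elements $g$ satisfies
$$
\ell(g)\geq\min(8a,6b,4c)\log q-md\log2 .
$$
\item It is torsion-free if $q^a>2^{md}$.
\end{enumerate}
\end{proposition}

\begin{IEEEproof}
1) The index of $\Gamma(a,b,c)$ in $\Gamma(\p^a)$ is at most
$$
[\pi^a\Alt_m(R):\Lambda]=q^{(b-a)(D-k_3)+(c-b)(D-k_2)}.
$$
By Proposition \ref{prop:code} we have $D-k_3\leq3m$ and $D-k_2\leq2m$. It
remains to apply Lemma \ref{lem:phi}.

2) Let $u\geq a$ be the depth of $g$. If $u\geq c$, the claim follows from
\eqref{eq:four}. Suppose then that $u<c$, and let $Y=J(g-1)$. Since
$J\in\GL_m(R)$, the matrix $\pi^{-u}Y$ is integral, and its reduction
$\overline Y$ modulo $\pi$ is non-zero. By the definition of the code subgroup
there is a matrix $Z=\sum_iz_iZ_i\in\Lambda$ with $Y\equiv Z\bmod\pi^{2a}$.
As $u+1\leq c\leq2a$, every $z_i$ is divisible by $\pi^u$, and $\overline Y$ is
the reduction of $\sum_i(\pi^{-u}z_i)Z_i$.

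The coefficients with $i>k_2$ reduce to zero because $c>u$. Hence
$\overline Y\in\Sc_2$. If $u<b$, then all coefficients with $i>k_3$ reduce to
zero, and $\overline Y\in\Sc_3$. A minor that is non-zero modulo $\pi$ is
non-zero, so $r(g)$ is at least the rank of $\overline Y$. Proposition
\ref{prop:code} now gives
$$
r(g)\,u\geq
\begin{cases}
8a,&\text{if } a\leq u<b,\\
6b,&\text{if } b\leq u<c,
\end{cases}
$$
and the claim follows from \eqref{eq:rank}.

3) An element $g\neq1$ of finite order is elliptic. If it had depth at least
$a$, then \eqref{eq:rank} would give $q^a\leq2^{md}$.
\end{IEEEproof}

\subsection{The main theorem}

It remains to choose the parameters so that the different ranks give the same
bound on the length.

\begin{thm}\label{thm:main}
Let $n\geq5$, let $C_n$ be as in \eqref{eq:Cn}, and let $M$ be an arithmetic
hyperbolic $n$-orbifold of classical type. Then there are a constant $c_M$ and
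a sequence of finite covers $M_t\to M$ by manifolds such that
$\vol(M_t)\to\infty$ and
$$
\sys(M_t)\geq C_n\log\vol(M_t)-c_M .
$$
If $M$ is a congruence orbifold, then the $M_t$ are congruence manifolds.
\end{thm}

\begin{IEEEproof}
For an integer $t\geq1$ define
$$
\Gamma_t=
\begin{cases}
\Gamma(2t,2t,3t),&\text{if } n=5,\\
\Gamma(3t,4t,6t),&\text{if } n\geq6 .
\end{cases}
$$
In both cases $a\leq b\leq c\leq2a$. By Proposition \ref{prop:subgroup} we have
$[\Gamma:\Gamma_t]\leq q^{m^2+\kappa t}$, and every loxodromic element of
$\Gamma_t$ has length at least $\lambda t\log q-md\log2$, where
$$
\begin{array}{lll}
\lambda=12,&\kappa=2D+2m=42,&\text{if } n=5,\\[2pt]
\lambda=24,&\kappa=3D+7m=\frac12(n+1)(3n+14),&\text{if } n\geq6 .
\end{array}
$$
In either case $\lambda/\kappa=C_n$.

Write $M=\Gamma_M\backslash\HH^n$ with $\Gamma_M$ commensurable with $\Gamma$,
and let $M_t=(\Gamma_M\cap\Gamma_t)\backslash\HH^n$. For large $t$ the group
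$\Gamma_t$ is torsion-free, so $M_t$ is a manifold. Its degree over $M$ is at
most $[\Gamma_M:\Gamma_M\cap\Gamma]\,[\Gamma:\Gamma_t]$, and its closed
geodesics correspond to loxodromic elements of $\Gamma_M\cap\Gamma_t$.
Therefore
\begin{equation}\label{eq:both}
\log\vol(M_t)\leq\kappa t\log q+c_1,\qquad
\sys(M_t)\geq\lambda t\log q-md\log2,
\end{equation}
with $c_1$ independent of $t$. Eliminating $t$ gives the stated inequality with
$c_M=C_nc_1+md\log2$.

To see that the volumes tend to infinity, fix a loxodromic element
$\gamma\in\Gamma_M$. A subgroup of index $N$ contains $\gamma^j$ for some
$1\leq j\leq N$, so the corresponding cover has systole at most
$N\ell(\gamma)$. Since $\sys(M_t)\to\infty$, the degrees tend to infinity.
Finally, $\Gamma_t$ contains $\Gamma(\p^{6t})$, and an intersection of two
congruence subgroups is again one. This proves the last statement.
\end{IEEEproof}

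\begin{corollary}\label{cor:beta}
For every $n\geq5$ we have $S_n(V)\geq C_n\log V-O_n(1)$ as $V\to\infty$. In
particular
$$
\beta_n\geq C_n>\frac{8}{n(n+1)} .
$$
\end{corollary}

\begin{IEEEproof}
Take for $M$ the compact orbifold of Example \ref{ex:sqrt2}. Given a large $V$,
let $t$ be the largest integer with $\kappa t\log q+c_1\leq\log V$, and apply
\eqref{eq:both}. The ratio of $C_n$ to $8/(n(n+1))$ is $15/14$ for $n=5$, and
it is $6n/(3n+14)>1$ for $n\geq6$.
\end{IEEEproof}

\section{Low dimensions}\label{sec:low}

The constants are compared in Table \ref{tab:const}. We have $C_n>1/(n-1)$
exactly for $n=5,6,7$.

\begin{table}[ht]
\caption{Constants in front of $\log\vol$.}\label{tab:const}
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$n$ & principal covers \cite{Mur} & half of the volume bound & $C_n$\\
\hline
$5$ & $4/15=0.266\ldots$ & $1/4=0.25$ & $2/7=0.285\ldots$\\
$6$ & $4/21=0.190\ldots$ & $1/5=0.2$ & $3/14=0.214\ldots$\\
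$7$ & $1/7=0.142\ldots$ & $1/6=0.166\ldots$ & $6/35=0.171\ldots$\\
$8$ & $1/9=0.111\ldots$ & $1/7=0.142\ldots$ & $8/57=0.140\ldots$\\
$n\to\infty$ & $\sim8/n^2$ & $\sim1/n$ & $\sim16/n^2$\\
\hline
\end{tabular}
\end{center}
\end{table}

The proofs in Section \ref{sec:covers} use only the properties listed in
Proposition \ref{prop:code}, so any codes with these properties will do. In
dimension five there is a particularly simple choice.

\begin{exam}
Let $n=5$ in Example \ref{ex:sqrt2}, with an order $\OO$ that agrees with
$M_6(\OO_F)$ away from $2$. Take $\p=(3+\sqrt2)$, so that $q=7$. Since $2$ is
not a cube in $\F_7$, the matrices
$$
P=\begin{pmatrix}x&2z&2y\\ y&x&2z\\ z&y&x\end{pmatrix},\qquad x,y,z\in\F_7,
$$
form a field with $7^3$ elements. Hence the matrices
$$
\begin{pmatrix}0&P\\-P^T&0\end{pmatrix}
$$
form a subspace of codimension $12$ in $\Alt_6(\F_7)$ whose non-zero elements
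are all invertible. We may use it as $\Sc_2$, with $\Sc_3=\{0\}$. This gives
closed hyperbolic $5$-manifolds $M_t$ with
$$
\sys(M_t)\geq12t\log7-12\log2,\qquad\vol(M_t)=O(7^{42t}).
$$
To get the same length from \eqref{eq:four} alone, one has to pass to
$\Gamma(\p^{3t})$, for which the volume estimate is $O(7^{45t})$.
\end{exam}

\begin{remark}
For $n=5$ and $n=6$ no larger code over $\F_q$ can take the place of $\Sc_2$.
When $m=6$ the Pfaffian is a cubic form, so by the Chevalley--Warning theorem
it has a non-trivial zero on every subspace of dimension four. When $m=7$, the
bound of Delsarte and Goethals \cite{DG} says that a subspace of $\Alt_7(\F_q)$
with minimum rank six has dimension at most seven. Both bounds are met by
$\Sc_2$.
\end{remark}

\section{Conclusions}\label{sec:conc}

We have constructed congruence covers of arithmetic hyperbolic manifolds whose
systoles grow faster than the optimal rate for principal congruence covers, in
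every dimension $n\geq5$. A rank-metric code forces every element of small depth
to have high rank, and for an element of high rank a non-zero determinant is
divisible by a high power of the level. In particular, there are closed
hyperbolic $5$- and $6$-manifolds of arbitrarily large volume with systole at
least $\frac27\log\vol-O(1)$ and $\frac3{14}\log\vol-O(1)$, respectively.

We have not proved that $C_n$ is optimal among congruence covers, and the value
of $\beta_n$ remains open. The method gives nothing new for $n\leq4$, where
loxodromic elements have rank at most four.

\begin{thebibliography}{99}

\bibitem{BaSl} E.~S. Barnes and N.~J.~A. Sloane, ``New lattice packings of
spheres,'' \emph{Canad. J. Math.}, vol.~35, 1983.

\bibitem{BR} J.-C. Belfiore and G.~Rekaya, ``Quaternionic lattices for
space-time coding,'' in \emph{Proc. IEEE Information Theory Workshop}, Paris,
2003.

\bibitem{BBKS} M.~Belolipetsky, N.~Bogachev, A.~Kolpakov, and L.~Slavich,
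``Subspace stabilisers in hyperbolic lattices,'' arXiv:2105.06897.

\bibitem{BHC} A.~Borel and Harish-Chandra, ``Arithmetic subgroups of algebraic
groups,'' \emph{Ann. of Math.}, vol.~75, 1962.

\bibitem{BS} P.~Buser and P.~Sarnak, ``On the period matrix of a Riemann
surface of large genus,'' \emph{Invent. Math.}, vol.~117, 1994.

\bibitem{Del} P.~Delsarte, ``Bilinear forms over a finite field, with
applications to coding theory,'' \emph{J. Combin. Theory Ser. A}, vol.~25,
1978.

\bibitem{DG} P.~Delsarte and J.-M. Goethals, ``Alternating bilinear forms over
$GF(q)$,'' \emph{J. Combin. Theory Ser. A}, vol.~19, 1975.

\bibitem{EKM} V.~Emery, I.~Kim, and P.~G.~P. Murillo, ``On the systole growth
in congruence quaternionic hyperbolic manifolds,'' arXiv:1911.01170.

\bibitem{ES} P.~Erd\H{o}s and H.~Sachs, ``Regul\"are Graphen gegebener
Taillenweite mit minimaler Knotenzahl,'' \emph{Wiss. Z. Martin-Luther-Univ.
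Halle-Wittenberg Math.-Natur. Reihe}, vol.~12, 1963.

\bibitem{Gab} E.~M. Gabidulin, ``Theory of codes with maximum rank distance,''
\emph{Probl. Inform. Transm.}, vol.~21, 1985.

\bibitem{Gro} M.~Gromov, ``Systoles and intersystolic inequalities,'' in
\emph{Actes de la Table Ronde de G\'eom\'etrie Diff\'erentielle (Luminy,
1992)}, Soc. Math. France, 1996.

\bibitem{KSV} M.~G. Katz, M.~Schaps, and U.~Vishne, ``Logarithmic growth of
systole of arithmetic Riemann surfaces along congruence subgroups,'' \emph{J.
Differential Geom.}, vol.~76, 2007.

\bibitem{Kim} I.~Kim, ``Systole on locally symmetric spaces,''
arXiv:1905.04406.

\bibitem{KMRT} M.-A. Knus, A.~Merkurjev, M.~Rost, and J.-P. Tignol, \emph{The
Book of Involutions}. Amer. Math. Soc., 1998.

\bibitem{LLM} S.~Lapan, B.~Linowitz, and J.~S. Meyer, ``Systole inequalities up
congruence towers for arithmetic locally symmetric spaces,'' arXiv:1710.00071.

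\bibitem{Mur} P.~G.~P. Murillo, ``Systole of congruence coverings of arithmetic
hyperbolic manifolds,'' with an appendix by C.~D\'oria and P.~G.~P. Murillo,
\emph{Groups Geom. Dyn.}, vol.~13, 2019; arXiv:1610.03870.

\bibitem{Sur} P.~G.~P. Murillo, ``On systole, kissing number and volume of
arithmetic manifolds,'' arXiv:2509.00857.

\end{thebibliography}

\end{document}
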